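\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{times}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\bigskip}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}

\begin{document}

\title{Non-uniqueness for the\\ no-slip thin film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the no-slip thin film equation
$u_t+\partial_x[u^3u_{xxx}]=0$ on the circle has initial values of
finite energy that give rise to a continuum of solutions, each of them
smooth and strictly positive for all $t>0$. Such initial values are
dense among the nonnegative $H^1$-functions that have a zero.
Pukhnachev's model for a film on a horizontal cylinder likewise has a
continuum of solutions that are strong for $t>0$, for data arbitrarily
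close to its stable hanging drop. All these solutions satisfy the
energy inequality and are limits of Bernis--Friedman approximations.
They come from a cascade of steep droplets, in which each droplet
controls whether the next larger one can drain.
\end{abstract}

\section{Introduction and description of the results}

In the lubrication approximation, the thickness of a viscous film
driven by surface tension satisfies
\begin{equation}\label{eq:basic}
u_t+\partial_x[u^nu_{xxx}]=0\,.
\end{equation}
A liquid that adheres to the solid has $n=3$, while smaller exponents
describe slip. If the film coats a horizontal cylinder at rest, then
gravity and the curvature of the cylinder contribute two more
terms~\cite{Pukh}. To cover both situations, we consider
\begin{equation}\label{eq:PDE}
u_t+\partial_x\bigl[u^3(u_{xxx}+\alpha^2u_x-\gamma\sin x)\bigr]=0\,,
\qquad x\in\Omega=\RR/(2\pi\ZZ)\,,
\end{equation}
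with $\alpha,\gamma\ge0$. Pukhnachev's model is the case
$\alpha=\gamma=1$.

Burchard, Chugunova and Stephens~\cite{BCS} showed for this model that
solutions obeying suitable energy and entropy inequalities converge to
a drop that hangs from the cylinder. They had to argue without knowing
whether the equation defines a dynamical system, and they singled out
well-posedness as a basic open problem. We will prove that
Eq.~(\ref{eq:PDE}) is not well-posed in the energy space, even if
solutions are required to wet the whole surface at once. More precisely,
\begin{itemize}
\item every nonnegative $H^1$-function with a zero can be approximated
in $H^1$ by initial values that vanish at only one point and have a
continuum of global solutions;
\item these solutions are limits of the regularization of Bernis and
Friedman, satisfy the energy inequality, and have finite entropy for
every $t>0$;
\item for $\alpha=\gamma=0$, all of them are smooth and strictly
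positive for $t>0$.
\end{itemize}
The initial values that we construct have infinite entropy.
Whether solutions with finite {\em initial} entropy are unique is not
decided here.

The existence theory for Eq.~(\ref{eq:basic}) is due to Bernis and
Friedman~\cite{BF}, and was refined in~\cite{BBD,BP}. Uniqueness holds
as long as a solution is bounded away from zero. Positive data are known
to stay positive for $n\ge4$~\cite{BF}, for $n\ge\frac72$~\cite{BBDK},
and, by a recent computer-assisted theorem of Hilder and
Jansen~\cite{HJ}, for $n\ge\frac{87}{38}$. The no-slip equation thus
defines a global semiflow on the positive functions in $H^1$. Our result
shows that this semiflow has no continuous extension to the nonnegative
functions. For data with zeroes, uniqueness has been established near
special profiles~\cite{GKO,John,GW}, for a Dirac mass when
$n=1$~\cite{MMT}, and by Taranets and Chugunova~\cite{TC} for solutions
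with a prescribed structure at finitely many contact points.

The closest earlier results are two examples of non-uniqueness.
Beretta, Bertsch and Dal Passo~\cite[Section 5]{BBD} constructed pairs
of solutions, one of which becomes positive while the other keeps its
zeroes. Cuesta, Kn\"upfer and Vel\'azquez~\cite{CKV} showed that a corner
$|x|$ may either persist or lift off in a self-similar way. In these
examples the solutions differ in what they do at a zero, and one may
hope to restore uniqueness by a condition on the contact angle, or by
insisting on instant wetting. No such condition can separate the
solutions found here, since for Eq.~(\ref{eq:basic}) they have no
contact points at any positive time.

The mechanism comes from Tanner's law~\cite{Tanner} (see~\cite{DM} for
rigorous results), which we use only as a guide. A droplet with slope
$\theta$ advances over a film of thickness $e^{-L}$ with a speed of order
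$\theta^3/L$. A short stretch of extremely thin film therefore acts as a
{\em barrier}: a steep droplet crosses it quickly, while a shallow one is
held up for a long time. We place a sequence of ever smaller and steeper
droplets, separated by barriers, to the right of the origin. To the left
of the origin lies a reservoir. If all barriers to the left of the $j$-th
droplet open early, it drains into the reservoir and becomes too shallow
to cross the barrier on its right. If they stay closed, it does cross.
Each scale thus inhibits the next larger one, and since there is no
smallest scale, the data do not determine the outcome.

Non-uniqueness through a chain of scales that inhibit each other
was found by Palasek~\cite{Pal} for a dyadic model and by Coiculescu and
Palasek~\cite{CP} for the Navier--Stokes equation. Hou, Qin, Song and
Zhang~\cite{HQSZ} steer a finite cascade by one parameter at its smallest
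scale, as we will do. Our construction is not perturbative: the
droplets merge in ways that we never describe, and the solutions are
found with the intermediate value theorem.

\bigskip
{\bf Outline of the paper.} \ The {\em energy} of Eq.~(\ref{eq:PDE}) is
$$
E(u)=\int_\Omega\Bigl\{\frac12\bigl(u_x^2-\alpha^2u^2\bigr)
-\gamma u\cos x\Bigr\}\,dx\,.
$$
As in~\cite[Section 4]{BCS}, a {\em global strong solution} is a
nonnegative function in the space
$L^2_{loc}((0,\infty),H^2(\Omega))$ such that
\begin{equation}\label{eq:strong}
\int_0^\infty\!\!\int_\Omega\bigl\{u\varphi_t
-(u_{xx}+\alpha^2u+\gamma\cos x)(u^3\varphi_x)_x\bigr\}\,dxdt=0
\end{equation}
for all smooth $\varphi$ with compact support in
$\Omega\times(0,\infty)$.

Section~\ref{sec:mass} contains local entropy and energy estimates for
the regularized equation, with cutoffs that move with the fluid. In
Section~\ref{sec:steep} we show that a film can combine a steep slope
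with small dissipation only if it is exponentially thin on both sides.
The initial values are defined in Section~\ref{sec:data}. The core of the
paper is Section~\ref{sec:barriers}, where we prove that a steep droplet
cannot remain trapped, and that a barrier survives if the droplet next to
it drains early. For the second statement we average the displacement of
the fluid over many scales of mass, an idea used by Kn\"upfer, Roodenburg
and Vel\'azquez~\cite{KRV} to prove that no-slip contact lines are pinned.
We must show in addition that almost no energy reaches the barrier. The
main result, Theorem~\ref{thm:main}, follows in Section~\ref{sec:main}.
The theorem of Hilder and Jansen is needed only for its last assertion.

\section{Energy and entropy in mass coordinates}
\label{sec:mass}

We work with the regularization of Bernis and Friedman,
\begin{equation}\label{eq:reg}
u_t+(uv)_x=0\,,\qquad uv=f(u)(u_{xxx}+g)\,,\qquad
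f(u)=\frac{u^4}{u+\delta}\,,
\end{equation}
where $0<\delta\le1$ and $g=\alpha^2u_x-\gamma\sin x$. Note that
$f(u)\le u^3$, and that $f(u)\ge\frac12u^3$ for $u\ge\delta$.

A strictly positive initial value in $H^1$ has a local solution
that is continuous in $H^1$, smooth for $t>0$, and can be continued while
it stays positive. It conserves the mass $M=\int_\Omega u\,dx$ and
satisfies
\begin{equation}\label{eq:energy}
E(u(\cdot,t_2))+\int_{t_1}^{t_2}\!\!\int_\Omega f(u)(u_{xxx}+g)^2\,dxdt
=E(u(\cdot,t_1))\,.
\end{equation}
Since $\int_\Omega u^2\,dx\le CM(M+\|u_x\|_2)$, it is bounded in $H^1$, and
hence in ${\cal C}^{1/2}$. Lemma~\ref{lem:entropy} below bounds
$\delta\int_\Omega u^{-9/4}\,dx$ on finite time intervals. Together with
the H\"older estimate this keeps $u$ away from zero, so the solution is
global (cf.~\cite{BF}). The usual $H^1$-estimate for the difference of two
positive solutions and Gronwall's lemma show that, for fixed $\delta$,
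the solution (in $C_tH^1_x$) and its flux (in $L^2_{x,t}$) depend
continuously on the data on finite time intervals.

From now on, $c$ and $C$ denote positive constants that depend only on
$\alpha$, $\gamma$, an upper bound for the $H^1$-norm of the data, and a
lower bound for the mass. Then $\|u\|_{H^1}+\|g\|_2\le C$. Setting
$$
D(t)=1+\int_\Omega f(u)\bigl\{u_{xxx}^2+(u_{xxx}+g)^2\bigr\}\,dx\,,
$$
we have
\begin{equation}\label{eq:D}
\int_\Omega\frac{v^2}{u}\,dx\le D(t)\,,\qquad\int_0^1D(t)\,dt\le C\,.
\end{equation}

The {\em label} of the fluid at $(x,t)$ is the function $m$ with
$m_x=u$, $m_t=-uv$ and $m(x,0)=\int_0^xu(y,0)\,dy$. A point with fixed
label moves with velocity $v$. We regard $m$ as an element of
$\RR/M\ZZ$, and write $|m|$ for its distance from zero.

Our {\em entropy} density is the solution
$$
G(u)=\tfrac{16}{45}\,u^{-5/4}+\tfrac{16}{117}\,\delta u^{-9/4}
$$
of $fG''=u^{-1/4}$. It is decreasing, with $G(u)\ge\frac13u^{-5/4}$ for
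all $u>0$ and $G(u)\le u^{-5/4}$ for $u\ge\delta$. Put
$$
H=u^{-1/4}\Bigl(u_{xx}^2+\frac{u_x^4}{u^2}\Bigr)\,.
$$
For $K\subset\Omega\times\RR/M\ZZ$, let $S(K,t)$ and ${\cal H}(K,t)$ be the
integrals of $G(u)$ and $H$ over the set of $x$ with $(x,m(x,t))\in K$.
Usually $K$ will restrict only the label, and we omit $K$ when it is the
whole space. We denote by $K^\ell$ the closed $\ell$-neighbourhood of $K$
in the maximum metric.

The first lemma is a version of the local entropy estimates
of~\cite{BBD} for moving cutoffs.

\begin{lemma}[Local entropy bound.]\label{lem:entropy}
For $0<\ell\le1$ and $0\le t_1\le t_2$,
$$
S(K,t_2)+c\int_{t_1}^{t_2}{\cal H}(K,t)\,dt
\le S(K^\ell,t_1)+C\ell^{-4}(t_2-t_1)\,.
$$
\end{lemma}

\begin{proof}
Choose $0\le\chi\le1$, equal to one on $K$ and supported in $K^\ell$, with
$|\nabla\chi|\le C\ell^{-1}$ and $|\nabla^2\chi|\le C\ell^{-2}$. Let
$\psi=\chi^4$, evaluated at $(x,m(x,t))$. By Eq.~(\ref{eq:reg}),
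$$
\frac{d}{dt}\int_\Omega\psi G\,dx
=\int_\Omega(u_{xxx}+g)\bigl(\psi u^{-1/4}u_x+\beta\bigr)\,dx\,,
$$
where $\beta=fG'\,\partial_1\psi+f\cdot(uG'-G)\,\partial_2\psi$.
The functions $fG'$ and $f\cdot(uG'-G)$ are bounded by $Cu^{3/4}$, and
their derivatives by $Cu^{-1/4}$. Therefore
$$
|\beta|\le C\ell^{-1}\,,\qquad
|\beta_x|\le C\ell^{-2}\chi^2u^{3/4}+C\ell^{-1}\chi^3u^{-1/4}|u_x|\,.
$$
Write $X=u_{xx}$ and $Y=u_x^2/u$, and integrate the term with $u_{xxx}$ by
parts. The leading contribution is
$-\int_\Omega\psi u^{-1/4}(X^2-\frac14XY)\,dx$. We split
$$
X^2-\tfrac14XY=\bigl(X^2-XY+\tfrac5{16}Y^2\bigr)
+\tfrac34\bigl(XY-\tfrac5{12}Y^2\bigr)\,.
$$
The first form is positive definite, and the second satisfies
$$
\int_\Omega\psi u^{-1/4}\bigl(XY-\tfrac5{12}Y^2\bigr)\,dx
=-\frac13\int_\Omega\psi_xu^{-5/4}u_x^3\,dx\,.
$$
In the remaining terms we use $|u_{xx}|\le u^{1/8}H^{1/2}$,
$|u_x|\le u^{9/16}H^{1/4}$ and $u\le C$. This bounds the time derivative by
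$$
\int_\Omega\Bigl\{-c\,\psi H+C\ell^{-1}(\psi H)^{3/4}
+C\ell^{-2}(\psi H)^{1/2}+C|g|(\psi H)^{1/4}+C\ell^{-1}|g|\Bigr\}\,dx\,,
$$
and Young's inequality completes the proof.
\end{proof}

The quantity
$$
P=u_x^2-2uu_{xx}\,,\qquad P_x=-2uu_{xxx}\,,
$$
is constant on a parabolic droplet, where it equals the square of the
contact slope. It appears in the flux of energy across labels.

\begin{lemma}[Local energy bound.]\label{lem:local-energy}
If $\chi=\chi(m)$ is smooth and $0\le\chi\le1$, then
$$
\frac{d}{dt}\int_\Omega\chi u_x^2\,dx+\int_\Omega\chi\frac{v^2}{u}\,dx
\le C+\int_\Omega uv\bigl[\chi'(2P-5u_x^2)-2\chi''u^2u_x\bigr]\,dx\,.
$$
\end{lemma}

\begin{proof}
Two integrations by parts give
\begin{align*}
\frac{d}{dt}\int_\Omega\chi u_x^2\,dx
&=-\int_\Omega uv\bigl[\chi'u_x^2+2(\chi u_x)_{xx}\bigr]\,dx\\
&=-\int_\Omega uv\bigl[2\chi u_{xxx}+\chi'(3u_x^2+4uu_{xx})
+2\chi''u^2u_x\bigr]\,dx\,.
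\end{align*}
Now $3u_x^2+4uu_{xx}=5u_x^2-2P$, and
$-2uv\,u_{xxx}\le-f(u_{xxx}+g)^2+fg^2\le-v^2/u+Cg^2$.
\end{proof}

The inequalities of Bernis~\cite{Bernis} fail at $n=3$, but only by
powers of a logarithm. We need the following consequence.

\begin{lemma}[Energy on a small set of labels.]\label{lem:Bernis}
Suppose that $u\ge e^{-21L}\ge\delta$ on $\Omega$ at some time $t>0$,
where $L\ge2$. Then, at that time, every interval $I$ that carries mass
at most $2\ell$ satisfies
$$
\int_Iu_x^2\,dx\le C(L^2D\ell)^{1/3}\,.
$$
\end{lemma}

\begin{proof}
For $\kappa=1/L$ we have
$$
-\int_\Omega u^{1-\kappa}u_x^3u_{xxx}\,dx
=3\int_\Omega u^{1-\kappa}u_x^2u_{xx}^2\,dx
+\frac{\kappa(1-\kappa)}5\int_\Omega u^{-1-\kappa}u_x^6\,dx\,.
$$
Since $c\le u^{-\kappa}\le C$, Schwarz' inequality yields
$\int_\Omega u^{-1}u_x^6\,dx\le CL^2D$. By H\"older's inequality, the
integral in the claim is at most
$(CL^2D)^{1/3}(\int_Iu^{1/2}\,dx)^{2/3}$, and
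$\int_Iu^{1/2}\,dx\le C\ell^{1/2}$.
\end{proof}

\section{Steep points}
\label{sec:steep}

This section concerns the profile at one fixed positive time. We measure
steepness by
$$
Z=\max\bigl\{|u_x|,|P|^{1/2}\bigr\}\,,
$$
and fix the constant $A=10^6$. The lemma says that a point where $Z^5$ is
much larger than the dissipation lies on a small droplet, whose two edges
descend to an exponentially small height.

\begin{lemma}[Steep points lie between thin regions.]\label{lem:steep}
Let $N\ge C$ and $\delta\le e^{-AN}$. Assume that
$$
u(x_0)\ge e^{-N}\,,\qquad Z(x_0)^5\ge AND\,.
$$
Then there are intervals $I_-$ to the left and $I_+$ to the right of
$x_0$, both contained in the $CN^{-1/5}$-neighbourhood of $x_0$, such that
$$
\int_{I_\pm}G(u)\,dx\ge e^{20N}\,.
$$
The mass between $I_-$ and $I_+$ is at least $e^{-4N}$.
\end{lemma}

\begin{proof}
Regard $u$ as a periodic function on $\RR$, write $Z$ for $Z(x_0)$, and set
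$$
\zeta=Z\int_{x_0}^x\frac{dy}{u(y)}\,,\qquad q=\frac{u_x}{Z}\,,\qquad
Q=\frac{P}{Z^2}\,.
$$
Then $\max\{|q(0)|,|Q(0)|\}=1$, and
\begin{equation}\label{eq:Riccati}
(\log u)_\zeta=q\,,\qquad q_\zeta=\tfrac12(q^2-Q)\,,\qquad
Q_\zeta^2\,d\zeta=4Z^{-5}u^3u_{xxx}^2\,dx\,.
\end{equation}
Let $I=[-400N,400N]$ in the variable $\zeta$, and let $I'$ be the
component of $I\cap\{u\ge\delta\}$ that contains zero. By periodicity,
every value that $Q$ takes on $I'$ is taken on $I'$ within one period of
zero. Schwarz' inequality therefore gives
$$
|Q-Q(0)|^2\le400N\cdot\frac{8D}{Z^5}\le\frac1{64}\qquad\mbox{on }I'\,.
$$
In particular, $q_\zeta>0$ wherever $|q|\ge2$. Thus $q\ge-2$ for $\zeta>0$
and $q\le2$ for $\zeta<0$, so that
\begin{equation}\label{eq:lower}
u\ge e^{-N-2|\zeta|}>\delta\qquad\mbox{on }I'\,.
\end{equation}
It follows that $I'=I$.

We claim that $Q(0)\ge\frac12$. If not, then either $Q(0)=-1$ and
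$q_\zeta\ge\frac12(q^2+\frac78)$ on $I$, or $|q(0)|=1$ and
$q_\zeta\ge\frac12(q^2-\frac58)$ on $I$. In both cases $q$ blows up within
a bounded distance from zero, which is impossible for large $N$.

Hence $Q\ge\frac38$ on $I$. By Eq.~(\ref{eq:Riccati}), the function
$y=u^{-1/2}$ satisfies $y_{\zeta\zeta}=\frac14Qy\ge\frac1{16}y$. Let $u_*$ be
the maximum of $u$ on $I$, attained at $\zeta_*$. Comparing $y$ with a
hyperbolic cosine, we find
$$
u\le4u_*e^{-|\zeta-\zeta_*|/2}\qquad\mbox{on }I\,.
$$
Since $e^{-N}\le u(x_0)\le u_*\le C$, this implies $|\zeta_*|\le3N$.
It also shows that the length of $I$ in the variable $x$ is at most
$16u_*/Z\le CN^{-1/5}$.

Define $I_\pm$ by $200N\le\pm\zeta\le400N$. There we have
$u\le\min\{e^{-96N},\frac12u_*\}$. The H\"older continuity of $u$ gives
$\frac12u_*\le C(u_*/Z)^{1/2}$, that is, $Z\le C/u_*\le Ce^N$. Consequently,
$$
\int_{I_\pm}G(u)\,dx\ge\frac1{3Z}\int_{I_\pm}u^{-1/4}\,d\zeta\ge e^{20N}\,.
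$$
Finally, by Eq.~(\ref{eq:lower}) the interval $|\zeta|\le1$ carries mass
$Z^{-1}\int_{-1}^1u^2\,d\zeta\ge ce^{-3N}$.
\end{proof}

\section{A cascade of droplets}
\label{sec:data}

Let $\bar u\in H^1(\Omega)$ be nonnegative and have a zero. We measure $x$
from this zero; the resulting phase shift in the sine plays no role. As
$\sigma\to0$, the functions
$$
\phi=(\bar u-\sigma)_++\min\bigl\{|x|^{2/3},\sigma\bigr\}
$$
converge to $\bar u$ in $H^1$. Fix a small $\sigma>0$. Then
$\phi=|x|^{2/3}$ near the origin, and $\phi$ is positive elsewhere.

The slopes, times, widths and depths of the cascade are
\begin{equation}\label{eq:parameters}
\theta_j=\exp(10^j)\,,\quad\tau_j=(j!)^{-7}\,,\quad
w_j=\frac1{j^2\theta_j^2}\,,\quad L_j=\frac{\theta_j^5\tau_j}{j}\,.
\end{equation}
Let $x_j=2\sum_{i\ge j}w_i$. For $j\ge j_0$, we divide $[x_{j+1},x_j]$ into a
{\em droplet} and a {\em barrier},
$$
\Delta_j=[x_{j+1},x_j-w_j]\,,\qquad B_j=[x_j-w_j,x_j]\,.
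$$
The initial value $u_0$ is the continuous function that
\begin{itemize}
\item equals $e^{-L_j}$ on $B_j$ and $\theta_jw_j$ at the midpoint of
$\Delta_j$, for each $j\ge j_0$;
\item is affine on both halves of each $\Delta_j$, and on
$[x_{j_0},2x_{j_0}]$;
\item agrees with $\phi$ outside $(0,2x_{j_0})$.
\end{itemize}
It vanishes only at the origin. Since
$\int_{\Delta_j}(u_0)_x^2\,dx\le4j^{-2}$, we have $u_0\to\phi$ in $H^1$ as
$j_0\to\infty$. The constants $c$ and $C$ are therefore independent of
$j_0$. Throughout, $j_0$ is taken sufficiently large, depending on
$\alpha$, $\gamma$ and $\phi$. It is convenient to reset $L_{j_0-1}=0$.

We approximate $u_0$ by filling in the smallest barriers. For $k>j_0$,
let $\eta_k=\theta_k^{-10}$, and let $R_k$ be the interval from
$-\eta_k^{3/2}$ to the midpoint of $\Delta_{k-1}$. At its endpoints,
$u_0\ge\eta_k$. For $s\in[0,1]$ set
\begin{equation}\label{eq:family}
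u_0^{k,s}=\max\bigl\{u_0,\ \eta_{k+1}{\bf 1}_{R_{k+1}},\
s\,\eta_k{\bf 1}_{R_k}\bigr\}\,,\qquad\delta_k=e^{-AL_{k+1}}\,.
\end{equation}
These functions exceed $\delta_k$, depend continuously on $s$ in $H^1$,
and converge to $u_0$ in $H^1$ as $k\to\infty$, uniformly in $s$. Until
Theorem~\ref{thm:main}, $u$ denotes the solution of Eq.~(\ref{eq:reg}) with
$\delta=\delta_k$ and initial value $u_0^{k,s}$. No constant will depend on
$k$ or $s$. We call $B_j$ {\em intact} if it has not been raised, that is,
if $j_0\le j<k$, or if $j=k$ and $s=0$.

Let $\mu_j$ be the label of the midpoint of $B_j$ at $t=0$. If
$j_0\le j\le k$, or if $j=k+1$ and $s=0$, then
\begin{equation}\label{eq:mu}
\mu_j=\bigl(\tfrac12+o(1)\bigr)\theta_jw_j^2\,,\qquad
0<\mu_i\le\frac{\mu_j}{100}\quad(i>j)\,,
\end{equation}
where $o(1)$ refers to $j\to\infty$. We will often use that
$$
w_j=\theta_j^{-2+o(1)},\quad\mu_j=\theta_j^{-3+o(1)},\quad
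L_j=\theta_j^{5+o(1)},\quad\tau_j=\theta_j^{o(1)},\quad
\theta_{j+1}=\theta_j^{10}\,.
$$

For $\lambda\le\mu_{j_0}$, each component of $\{u_0<\lambda\}$ contains a
barrier $B_i$ with $e^{-L_i}<\lambda$. Passing to $u_0^{k,s}$ removes some
of these components and leaves the others unchanged as sets. A component
carries mass at most $2\pi\lambda$, so
\begin{equation}\label{eq:low}
u(x,0)<\lambda\ \Longrightarrow\
|m(x,0)-\mu_i|\le2\pi\lambda\ \mbox{ for some $i$ with }e^{-L_i}<\lambda\,.
\end{equation}

\begin{lemma}[Entropy away from the barriers.]\label{lem:away}
Let $j\ge j_0$ and $0<\ell\le\mu_{j_0}$. If a set of labels $K$ has distance
at least $\ell$ from every $\mu_i$ with $i\ge j$, then
$$
S(K,t)\le C\bigl(\ell^{-4}+e^{2L_{j-1}}\bigr)\,,\qquad0\le t\le1\,.
$$
\end{lemma}

\begin{proof}
By Eq.~(\ref{eq:low}), the initial value is at least
$\min\{\ell/13,e^{-L_{j-1}}\}$ at all points with labels in $K^{\ell/2}$.
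Apply Lemma~\ref{lem:entropy}.
\end{proof}

Taking $j+1$ in place of $j$, we obtain for $j_0\le j\le k$ that
\begin{equation}\label{eq:right}
S\bigl(\{|m|\ge\mu_j/8\},t\bigr)\le e^{3L_j}\,,\qquad0\le t\le1\,.
\end{equation}
This limits the slope near $B_j$, whatever happens on the smaller scales.

\begin{lemma}[Slope bound.]\label{lem:slope}
Let $j_0\le j\le k$ and $0<t\le1$. At every point with
$\frac14\mu_j\le m\le2\mu_j$ and $u\ge e^{-L_j}$, we have $Z^5\le AL_jD$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:steep} applies with $N=L_j$. The labels on $I_+$
lie between $\frac14\mu_j$ and $2\mu_j+CL_j^{-1/5}<\frac12M$. Its entropy
is at least $e^{20L_j}$, contradicting Eq.~(\ref{eq:right}).
\end{proof}

\section{Opening and survival of barriers}
\label{sec:barriers}

We record the state of the film on the two sides of the $j$-th droplet
at time $\tau_j$ by
$$
U_j=S\bigl(\{|m|\le\mu_j/8\},\tau_j\bigr)\,,\qquad
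V_j=S\bigl(\{|m-\mu_j|\le\mu_j/8\},\tau_j\bigr)\,.
$$
The first quantity sees all barriers $B_i$ with $i>j$, and the second sees
$B_j$. Both are continuous functions of $s$.

\begin{definition}{\em
Level $j$ is {\em open} if $U_j\le\theta_j^{20}$ and $V_j\le\theta_j^{20}$.}
\end{definition}

In the next two proofs we drop the index $j$ from $\theta_j$, $w_j$,
$L_j$ and $\mu_j$. The first lemma says that the droplet escapes on at
least one side, because keeping it trapped would dissipate more energy
than is available.

\begin{lemma}[A steep droplet escapes.]\label{lem:escape}
For $j_0\le j\le k$, we have $\min\{U_j,V_j\}<\theta_j^{20}$.
\end{lemma}

\begin{proof}
Suppose that $U_j,V_j\ge\theta^{20}$, and fix $t\in(0,\tau_j]$. By
Lemma~\ref{lem:entropy} on $[t,\tau_j]$, each of the sets
$\{|m|\le\mu/4\}$ and $\{|m-\mu|\le\mu/4\}$ carries entropy at least
$\theta^{20}-C\mu^{-4}\ge\frac12\theta^{20}$ at time $t$.

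We first locate this entropy in space. Let
$K=\{|x|\ge3x_j,\ |m|\le2\mu\}$. We claim that $u(\cdot,0)\ge\mu$ on
$K^\mu$. Otherwise, some component of $\{u(\cdot,0)<\mu\}$ contains a point
with $|x|\ge2x_j$ and $|m|\le3\mu$. It also contains a barrier $B_i$ with
$\mu_i\le10\mu$, and $i\ge j$ by Eq.~(\ref{eq:mu}). The component must then
contain one of the points $\pm2x_j$, where, however, $u_0\ge\mu$. This
proves the claim, and Lemma~\ref{lem:entropy} gives
$S(K,t)\le C\mu^{-4}\le\theta^{13}$.

It follows that there are points $a,b\in[-3x_j,3x_j]$ with
$$
|m(a,t)|\le\mu/4\,,\qquad|m(b,t)-\mu|\le\mu/4\,,
$$
at which $G(u)\ge\theta^{19}$, and hence $u<\theta^{-10}$. The interval
$[-3x_j,3x_j]$ has length at most $13w$ and mass less than $M/2$. Thus
$a<b$, and all labels in $[\mu/4,3\mu/4]$ occur between $a$ and $b$. At one
of these labels, $u\ge\mu/(26w)\ge\theta w/60$. From there to $b$ the height
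drops below $\theta^{-10}$, so we can find a point with
$$
\mu/4\le m\le5\mu/4\,,\qquad u\ge\theta^{-10}\,,\qquad
|u_x|\ge\theta/1000\,.
$$
By Lemma~\ref{lem:slope}, $D(t)\ge c\,\theta^5/L=cj/\tau_j$. Since $t$ was
arbitrary, $\int_0^{\tau_j}D\,dt\ge cj$. For large $j_0$ this contradicts
Eq.~(\ref{eq:D}).
\end{proof}

The second lemma says that if the way to the reservoir is clear at the
early time $\tau_{j+1}$, then $B_j$ is still in place at the late time
$\tau_{j-1}$.

\begin{lemma}[Survival of a barrier.]\label{lem:survive}
Assume that $B_j$ is intact and that level $j+1$ is open. Then, for
$0\le t\le\tau_{j-1}$, the interval $\{x:|m(x,t)-\mu_j|\le e^{-L_j/4}\}$ has
length greater than $w_j/2$.
\end{lemma}

\begin{proof}
Write $r=|m-\mu|$, and let $X(\ell,t)$ be the length of the interval
$\{r\le\ell\}$ at time $t$. We will follow the average
$$
\Phi(t)=\frac4L\int_{e^{-L/2}}^{e^{-L/4}}
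\Bigl(X(\ell,t)-\frac w2\Bigr)_+\,\frac{d\ell}{\ell}\,.
$$
Since $B_j$ is intact, $\Phi(0)\ge w/2$. Let $T$ be the first time in
$[0,\tau_{j-1}]$ when $\Phi$ vanishes, and $T=\tau_{j-1}$ if there is no such
time. As $X$ increases with $\ell$,
\begin{equation}\label{eq:bootstrap}
X(\ell,t)>w/2\qquad\mbox{for }\ell\ge e^{-L/4}\,,\ t<T\,.
\end{equation}
It suffices to show that $\Phi(T)>0$.

\smallskip
{\em Step 1: The speed of the barrier.} \ We start with a bound on the
height. Suppose that $\ell\le e^{-\theta}$ and $X(\ell,t)>w/2$, and that
$|u_x|\le Z_0$ at all points of $\{r\le\ell\}$ where $u\ge\ell$. The interval
$\{r\le\ell\}$ has mass $2\ell$, so it contains a point where $u\le4\ell/w$.
The derivative of $u^2$ with respect to the label is $2u_x$, and therefore
\begin{equation}\label{eq:height}
u^2\le\frac{16\ell^2}{w^2}+4Z_0\ell\le(1+4Z_0)\,\ell
\qquad\mbox{on }\{r\le\ell\}\,.
\end{equation}

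Let ${\cal A}$ be the set where $e^{-L/2}\le r\le e^{-L/4}$ and
$X(r,t)>w/2$. By Lemma~\ref{lem:slope} and Eq.~(\ref{eq:height}),
$u^2/r\le C(LD)^{1/5}$ on ${\cal A}$. The time derivative of $X(\ell,t)$ is
the difference of the velocities at the labels $\mu\pm\ell$. Setting
$$
D_*(t)=\int_{\{r\le e^{-L/4}\}}\frac{v^2}{u}\,dx\,,
$$
and using that $\int_{\cal A}(u/r)\,dx\le L/2$, we obtain for almost every $t$
$$
|\Phi'|\le\frac4L\int_{\cal A}|v|\,\frac ur\,dx
\le\frac4L\,D_*^{1/2}\Bigl(\int_{\cal A}\frac{u^2}{r}\,\frac ur\,dx\Bigr)^{1/2}
\le CL^{-2/5}D_*^{1/2}D^{1/10}\,.
$$
By H\"older's inequality and Eq.~(\ref{eq:D}), for $0\le t_1\le t_2\le1$,
\begin{equation}\label{eq:displacement}
|\Phi(t_2)-\Phi(t_1)|\le CL^{-2/5}(t_2-t_1)^{2/5}
\Bigl(\int_{t_1}^{t_2}D_*\,dt\Bigr)^{1/2}\,.
\end{equation}
Up to time $2\tau_{j+1}$ it will be enough that $D_*\le D$. For later times
we will prove that, if $T>2\tau_{j+1}$,
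\begin{equation}\label{eq:quiet}
\int_{2\tau_{j+1}}^TD_*\,dt\le Cj^{-11}\,.
\end{equation}

\smallskip
{\em Step 2: Only one very thin region is left.} \ Let $\mu'=\mu_{j+1}$, and
let $K_1$ be the set of labels within distance $\mu'/16$ of $0$ or of $\mu'$.
Since level $j+1$ is open, Lemma~\ref{lem:entropy} gives
$S(K_1,t)\le3\theta_{j+1}^{20}=3\theta^{200}$ for $\tau_{j+1}\le t\le1$.
Labels outside $K_1$ have distance at least $\mu'/20$ from every $\mu_i$
with $i>j$. We apply Lemma~\ref{lem:away} to them, and note that
$L_{j-1}\le\theta^{1/2}$. This yields
\begin{equation}\label{eq:one}
S(\{r\ge\ell\},t)\le C\ell^{-4}+e^\theta\,,\qquad
0<\ell\le1\,,\quad\tau_{j+1}\le t\le1\,.
\end{equation}
Combined with Eq.~(\ref{eq:right}), it shows that $S(t)\le2e^{3L}$ at these
times.

Let $\theta\le N\le\theta^2$ and $\tau_{j+1}\le t\le1$. We claim that
\begin{equation}\label{eq:better}
Z^5\le5AND\qquad\mbox{wherever }r\le e^{-N}\mbox{ and }u\ge e^{-5N}\,.
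\end{equation}
If not, Lemma~\ref{lem:steep} with $5N$ in place of $N$ provides two nearby
intervals, each of entropy at least $e^{100N}$, that are separated by mass
at least $e^{-20N}$. One of them lies in $\{r\ge\frac12e^{-20N}\}$, in
contradiction with Eq.~(\ref{eq:one}).

\smallskip
{\em Step 3: Little energy flows towards the barrier.} \ Consider the windows
$W=\{e^{-2N}\le r\le e^{-N}\}$ with $N=2^i\theta$ and $0\le i<j^{22}$. They do
not overlap, and $2N\le\theta^2\le L/4$. By Eq.~(\ref{eq:D}), we can fix one
of them for which
$$
\int_0^1D_W\,dt\le Cj^{-22}\,,\qquad\mbox{where}\quad
D_W=\int_W\frac{v^2}u\,dx\,.
$$
Let $\chi$ be a smooth function of $N^{-1}\log r$ with values in $[0,1]$
that equals one for $r\le e^{-2N}$ and zero for $r\ge e^{-N}$. We can
arrange that its derivatives with respect to the label satisfy
$|\chi'|\le C/(Nr)$ and $|\chi''|\le C/(Nr^2)$. Denote the integral on the
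right-hand side of Lemma~\ref{lem:local-energy} by ${\cal F}$. Then
$$
|{\cal F}|\le\frac CN\,D_W^{1/2}
\Bigl(\int_W\frac{u^3}{r^2}\Bigl(Z^4+\frac{u^4}{r^2}Z^2\Bigr)\,dx\Bigr)^{1/2}\,.
$$

Let $\tau_{j+1}\le t<T$. By Eqs.~(\ref{eq:bootstrap}), (\ref{eq:height}) and
(\ref{eq:better}), we have $u^2/r\le C(ND)^{1/5}$ on $W$. The part of $W$
where $u\ge e^{-5N}$ thus contributes at most
$CND\int_W(u/r)\,dx\le CN^2D$ to the last integral. Where $u<e^{-5N}$, we
use that $u^2/r\le1$, $u^3/r^2\le e^{-11N}$ and $Z^4\le CH$. This part
contributes at most $Ce^{-11N}(1+{\cal H}(W,t))$. By
Lemma~\ref{lem:entropy} and Eq.~(\ref{eq:one}),
$\int_{\tau_{j+1}}^1{\cal H}(W,t)\,dt\le Ce^{8N}$. Schwarz' inequality in
time now gives
\begin{equation}\label{eq:flux}
\int_{\tau_{j+1}}^T|{\cal F}|\,dt\le C\Bigl(\int_0^1D_W\,dt\Bigr)^{1/2}
\le Cj^{-11}\,.
\end{equation}

\smallskip
{\em Step 4: Little energy is stored near the barrier.} \ Since
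$S(\tau_{j+1})\le2e^{3L}$, Lemma~\ref{lem:entropy} bounds the integral of
$u_{xx}^2$ over $\Omega\times(\tau_{j+1},1)$ by $Ce^{3L}$. Hence there is a
time $t_*\in[\tau_{j+1},2\tau_{j+1}]$ with
$$
D(t_*)\le C/\tau_{j+1}\,,\qquad\|u_{xx}(\cdot,t_*)\|_2\le e^{2L}\,.
$$
At that time $|u_x|\le Ce^{2L}$, so $u\le2\min u$ on an interval of length
$ce^{-2L}\min u$. The bound $S(t_*)\le2e^{3L}$ forces
$\min u\ge e^{-21L}$. By Lemma~\ref{lem:Bernis},
$$
\int_\Omega\chi u_x^2\,dx\,\Big\vert_{t=t_*}
\le C\bigl(L^2\tau_{j+1}^{-1}e^{-\theta}\bigr)^{1/3}\le j^{-11}\,.
$$
We integrate Lemma~\ref{lem:local-energy} from $t_*$ to $T$. Since $\chi=1$
on $\{r\le e^{-L/4}\}$ and $T\le\tau_{j-1}\le j^{-11}$, the last estimate and
Eq.~(\ref{eq:flux}) prove Eq.~(\ref{eq:quiet}).

\smallskip
To conclude, we use Eq.~(\ref{eq:displacement}) before and after time
$2\tau_{j+1}$. By Eq.~(\ref{eq:parameters}),
$L^{-2/5}=wj^{12/5}\tau_j^{-2/5}$, and so
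\begin{align*}
|\Phi(T)-\Phi(0)|&\le Cwj^{12/5}\Bigl\{
\Bigl(\frac{\tau_{j+1}}{\tau_j}\Bigr)^{2/5}
+\Bigl(\frac{\tau_{j-1}}{\tau_j}\Bigr)^{2/5}j^{-11/2}\Bigr\}\\
&\le Cw\bigl(j^{-2/5}+j^{-3/10}\bigr)\,.
\end{align*}
For large $j_0$ this is less than $w/2$, and $\Phi(T)>0$.
\end{proof}

The interval in Lemma~\ref{lem:survive} has mass $2e^{-L_j/4}$. For
$t\le\tau_{j-1}$, it therefore contains a set of measure at least $w_j/4$ on
which
\begin{equation}\label{eq:thin}
u\le8e^{-L_j/4}/w_j\le e^{-\theta_j}\,.
\end{equation}
Its labels are counted in both $V_j$ and $U_{j-1}$. Thus, for intact $B_j$,
\begin{equation}\label{eq:inhibit}
\mbox{level $j+1$ is open}\quad\Longrightarrow\quad
V_j>\theta_j^{20}\ \mbox{ and, if $j>j_0$,}\ \ U_{j-1}>\theta_{j-1}^{20}\,.
\end{equation}

\section{Non-uniqueness}
\label{sec:main}

In this section we carry the dependence on $s$ from the smallest scale
to the largest, and then let $k\to\infty$. The solutions will belong to the
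following class.

\begin{definition}{\em
A global strong solution $u$ of Eq.~(\ref{eq:PDE}) is {\em admissible} with
initial value $u_0$ if it is continuous on $\Omega\times[0,\infty)$, bounded
in $H^1$, and has these properties:
\begin{itemize}
\item[(i)] $u(\cdot,t)\to u_0$ in $H^1$ as $t\to0$;
\item[(ii)] for each $t_1>0$ there is a constant $C_1$ such that for all
$t_2\ge t_1$
$$
\int_\Omega u(x,t_2)^{-5/4}\,dx+\int_{t_1}^{t_2}\!\!\int_\Omega u_{xx}^2\,dxdt
\le C_1(1+t_2)\,;
$$
\item[(iii)] the set ${\cal T}$ of times with $\min u(\cdot,t)>0$ is open
and has full measure, and $u$ is smooth at all positive times in ${\cal T}$;
\item[(iv)] for $t_1\in{\cal T}\cup\{0\}$ and $t_2\ge t_1$,
$$
E(u(\cdot,t_2))+\int_{t_1}^{t_2}\!\!\int_\Omega
u^3(u_{xxx}+\alpha^2u_x-\gamma\sin x)^2\,dxdt\le E(u(\cdot,t_1))\,.
$$
\end{itemize}}
\end{definition}

When restarted at any time in ${\cal T}$, an admissible solution satisfies
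the $H^2$-bound and the energy inequality that are imposed
in~\cite[Section 4]{BCS}.

\begin{lemma}[Nested intervals.]\label{lem:nested}
Fix $k>j_0$. There are closed intervals
$[0,1]=\Sigma_k\supset\Sigma_{k-1}\supset\dots\supset\Sigma_{j_0}$ of
parameters $s$ such that, for each $j$, level $j+1$ is open at one endpoint
of $\Sigma_j$, and level $j$ is open at the other. Moreover,
$U_j\le\theta_j^{20}$ on $\Sigma_j$ for $j<k$.
\end{lemma}

\begin{proof}
For $s=1$, the initial value is at least $\eta_k$ at all points with
$|m|\le2\mu_k$. By Lemma~\ref{lem:entropy}, $U_k$ and $V_k$ are at most
$C\eta_k^{-5/4}+C\mu_k^{-4}\le\theta_k^{20}$, so level $k$ is open. In the
same way, level $k+1$ is open for $s=0$.

Suppose that $\Sigma_j$ has been found for some $j>j_0$, with level $j+1$
open at the endpoint $s'$ and level $j$ open at the endpoint $s''$. At $s'$
the barrier $B_j$ is intact (if $j=k$, then $s'=0$), and
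Eq.~(\ref{eq:inhibit}) gives
$$
U_{j-1}(s')>\theta_{j-1}^{20}\,.
$$
At $s''$ we apply Eq.~(\ref{eq:inhibit}) with $j-1$ in place of $j$, and get
$V_{j-1}(s'')>\theta_{j-1}^{20}$. By Lemma~\ref{lem:escape},
$$
U_{j-1}(s'')<\theta_{j-1}^{20}\,.
$$
Let $s^*$ be the point of $\Sigma_j$ closest to $s''$ where
$U_{j-1}=\theta_{j-1}^{20}$. Using Lemma~\ref{lem:escape} once more, we see
that $V_{j-1}(s^*)<\theta_{j-1}^{20}$. Hence level $j-1$ is open at $s^*$,
and we can take for $\Sigma_{j-1}$ the interval between $s''$ and $s^*$.
\end{proof}

For the last part of the theorem we use the following case of a result
of Hilder and Jansen~\cite[Theorems 2.3 and 3.2]{HJ}: {\em for $n=3$ and
every strictly positive initial value in $H^1(\Omega)$,
Eq.~(\ref{eq:basic}) has a unique positive classical solution, which exists
for all times, is continuous in $H^1$, and is smooth for $t>0$.}

\begin{theorem}[A continuum of solutions.]\label{thm:main}
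Let $\alpha,\gamma\ge0$, and let $\bar u\in H^1(\Omega)$ be nonnegative with
at least one zero. Every $H^1$-neighbourhood of $\bar u$ contains a
nonnegative function $u_0$ with exactly one zero for which
Eq.~(\ref{eq:PDE}) has a continuum of distinct admissible solutions. Each
of them is a locally uniform limit of positive solutions of
Eq.~(\ref{eq:reg}) with $\delta\to0$, whose initial values converge to
$u_0$ in $H^1$.

If $\alpha=\gamma=0$, then all these solutions are smooth and strictly
positive on $\Omega\times(0,\infty)$, and they satisfy the energy
inequality with equality.
\end{theorem}

\begin{proof}
Take $u_0$ from Section~\ref{sec:data}, with $\sigma$ small and $j_0$ large.
Write $\theta=\theta_{j_0}$. We distinguish solutions by the functional
$$
F(u)=\int_\Omega\frac{dx}{\max\{u(x,\tau_{j_0}),\theta^{-30}\}}\,,
$$
which is continuous under uniform convergence.

Fix $k>j_0$. At the endpoint of $\Sigma_{j_0}$ where level $j_0+1$ is open,
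Eq.~(\ref{eq:thin}) gives $F\ge\frac14w_{j_0}\theta^{30}\ge\theta^{27}$. At the
other endpoint, level $j_0$ is open. The labels that are not counted in
$U_{j_0}$ or $V_{j_0}$ have distance at least $\mu_{j_0}/10$ from every
$\mu_i$. By Lemma~\ref{lem:away}, $S(\tau_{j_0})\le3\theta^{20}$, and hence
$F\le\theta^{21}$. So for every $\rho\in[\theta^{21},\theta^{27}]$ there is an
$s\in\Sigma_{j_0}$ whose solution $u^k$ satisfies $F(u^k)=\rho$.

We fix $\rho$ and let $k\to\infty$. The $u^k$ are bounded in $H^1$, and their
fluxes are bounded in $L^2$. As in~\cite{BF}, they are uniformly H\"older
continuous in $x$ and $t$, and a subsequence converges locally uniformly
on $\Omega\times[0,\infty)$ to a function $u^\rho$. By parabolic regularity,
all derivatives converge locally uniformly where $t>0$ and $u^\rho>0$.
Since $F(u^\rho)=\rho$, different values of $\rho$ give different limits.

For $j_0\le i<k$, the parameter of $u^k$ lies in $\Sigma_i$. By
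Lemma~\ref{lem:nested} and Eq.~(\ref{eq:right}), the total entropy of $u^k$
at time $\tau_i$ is at most $\theta_i^{20}+e^{3L_i}$. This bound does not
depend on $k$, and $\tau_i\to0$. Lemma~\ref{lem:entropy} and lower
semicontinuity now give (ii). The same bounds show that, on compact
subsets of $\Omega\times(0,\infty)$, the second derivatives $u^k_{xx}$
converge weakly in $L^2$, and the first derivatives strongly. We can
therefore pass to the limit in the analogue of Eq.~(\ref{eq:strong}) for
Eq.~(\ref{eq:reg}), and $u^\rho$ is a global strong solution.

A nonnegative $H^2$-function is $O(|x-x_0|^{3/2})$ near a zero $x_0$, so that
its power $-\frac54$ is not integrable. Thus (ii) implies (iii). For
$t_1\in{\cal T}\cup\{0\}$, the energies $E(u^k(\cdot,t_1))$ converge to
$E(u^\rho(\cdot,t_1))$, and (iv) follows from Eq.~(\ref{eq:energy}) by lower
semicontinuity. As $t\to0$, we have $u^\rho(\cdot,t)\to u_0$ uniformly and
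weakly in $H^1$. The energy inequality with $t_1=0$ upgrades this to (i).

Finally, let $\alpha=\gamma=0$ and $t_1\in{\cal T}$. From time $t_1$ on,
$u^\rho$ is a positive classical solution until it first touches zero. On
that time interval it agrees with the global positive solution of Hilder
and Jansen, so it never touches zero. Since $t_1$ can be taken arbitrarily
small, $u^\rho$ is smooth and positive for all $t>0$. The energy identity
holds between any two positive times, and extends to $t=0$ by (i).
\end{proof}

For $\alpha=\gamma=0$, the smooth positive functions $u^\rho(\cdot,t_1)$
converge to the same limit $u_0$ in $H^1$ as $t_1\to0$, while the solutions
that start from them converge to the different limits $u^\rho$. This is why
the semiflow on positive data cannot be extended continuously.

The construction uses very thin barriers in an essential way. Indeed,
$w_jL_j\to\infty$, so that even $\log u_0$ fails to be integrable. In
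particular, we do not obtain the bound in (ii) with $t_1=0$, and uniqueness
of solutions that lie in $L^2((0,T),H^2(\Omega))$ up to the initial time
remains open.

\bigskip
{\bf Summary (Films without slip).} \ {\em
The equation $u_t+\partial_x[u^3u_{xxx}]=0$ on the circle has initial values
in $H^1$, positive except at one point, with a continuum of classical
solutions that are strictly positive for $t>0$ and attain their data in
$H^1$. For Pukhnachev's model
$$
u_t+\partial_x\bigl[u^3\,\partial_x(u_{xx}+u+\cos x)\bigr]=0\,,
$$
every $H^1$-neighbourhood of a hanging drop contains an initial value with
a continuum of admissible solutions.}

\end{document}
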